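\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\loc}{\mathrm{loc}}

\title{Existence of dislocations in the Swift-Hohenberg \\ equation on the plane: \\ a variational approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dislocation is a point defect at which stripes of a periodic pattern end. Such defects are common in experiments and simulations, but to our knowledge their existence as solutions of the isotropic Swift-Hohenberg equation on the plane has remained open. We prove that, close to onset, this equation has a stationary solution with an isolated dislocation. Far from the core the solution approaches parallel rolls, and its phase gains an odd number of periods around the core. It minimizes the energy under all compactly supported perturbations, and no symmetry is imposed. We augment the energy density by a divergence, chosen so that the result is nonnegative and vanishes on rolls. The necessary cancellation follows from translation invariance. This also shows that rolls are the exact ground states in two dimensions. We then impose phase conditions at every point of the plane. They turn the energy bound into control of the local phase and orientation, and hence into compactness for minimizing sequences.
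\end{abstract}

\section{Introduction}

Stripe patterns in convecting fluids, liquid crystals and block copolymers are rarely perfect. Their simplest imperfection is a dislocation: a small region where stripes end, surrounded by a slightly bent periodic pattern. Dislocations allow a pattern to change its wavelength, and they are easy to produce numerically. It is much harder to show that they correspond to true solutions. The surrounding stripes can be translated and rotated at no cost, so the distortion decays slowly, and the linearization has no spectral gap.

We study this problem for the Swift-Hohenberg (SH) equation~\cite{SH,CH}
\[
 \partial_t v=-(I+\Delta)^2v+\mu v-v^3,\qquad x\in\R^2,
\]
with $\mu>0$ small. After the scaling $v=\sqrt{\mu}\,u$, the stationary solutions satisfy
\begin{equation}\label{eq:SH}
 (I+\Delta)^2u=\mu(u-u^3).
\end{equation}
This is the Euler-Lagrange equation for the energy density
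\begin{equation}\label{eq:e}
 e(u)=\frac{1}{2\mu}(\Delta u+u)^2+W(u),\qquad W(u)=-\frac{u^2}{2}+\frac{u^4}{4}.
\end{equation}
We call $u\in H^2_{\loc}(\R^2)$ \emph{minimal} if $\int(e(u+\zeta)-e(u))\,dx\ge0$ for every compactly supported $\zeta\in H^2(\R^2)$. Periodic solutions that depend on one variable are called rolls.

The formal theory of dislocations in roll patterns goes back to~\cite{SZ,PZM}. It predicts that in a variational system a dislocation is at rest when the surrounding rolls have the wavenumber of least energy. The far field was computed in~\cite{MN}, and for smectic liquid crystals in~\cite{BM}. The closest rigorous result that we know is due to Haragus and Scheel~\cite{HS1}, who construct dislocations for an \emph{anisotropic} SH equation in an infinite \emph{strip}. For the isotropic equation, grain boundaries were constructed in~\cite{HS2,SW} and continued numerically in~\cite{LS}. These constructions use spatial dynamics and require periodicity in one direction, so they do not reach an isolated point defect. Defects in a reduced phase model were studied variationally in~\cite{EV}.

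Here we treat the isotropic equation on the whole plane. Let $U$ be the roll profile of Lemma~\ref{lem:roll}, and let $T$ be its period.

\begin{theorem}\label{th:intro}
There is $\mu_0>0$ such that the following holds for $0<\mu<\mu_0$. There exist a bounded smooth solution $\tilde u$ of~\eqref{eq:SH} on $\R^2$, an odd integer $b$, a radius $R$ and a smooth phase $\varphi:\{|x|\ge R\}\to\R/T\Z$ such that
\begin{equation}\label{eq:main}
 \tilde u(x)-U(\varphi(x))\to0\quad\text{and}\quad\nabla\varphi(x)\to(1,0)\quad\text{as }|x|\to\infty,
 \qquad \oint_{|x|=R}d\varphi=bT .
\end{equation}
The solution $\tilde u$ is minimal. In particular, the linearization $(I+\Delta)^2-\mu+3\mu\tilde u^2$ has no negative spectrum on $L^2(\R^2)$.
\end{theorem}

The Burgers number $|b|$ counts the periods of the pattern that end at the defect. We expect that one can take $|b|=1$, but we prove only that it is odd.

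It is natural to look for $\tilde u$ by minimizing the energy in excess of that of rolls. The first obstacle is to show that this excess is bounded below, which requires rolls to be \emph{exact} ground states in the plane. Periodic ground states are known in one dimension~\cite{LM,MPT}, and the spectral stability of rolls in the plane was determined in~\cite{Mielke}. In higher dimensions, striped ground states have been established for lattice and sharp interface models with long range interactions, see for instance~\cite{GS,DR}. We prove the corresponding statement for~\eqref{eq:e} in Theorem~\ref{th:ground}. The second obstacle is the continuous symmetry, which leaves the position and orientation of the rolls free to drift from place to place.

Our treatment of the symmetry is related to the work of van den Berg and Blanco~\cite{BB} on periodic patterns in a bounded cell. They select one translate by phase conditions and augment the energy accordingly. The identity that expresses translation invariance makes the multipliers vanish, and since the only neutral directions come from the symmetry, the augmented linearization has a gap. Our proof has two steps and uses no computer assistance. The first resembles their vanishing of the multipliers, and the second uses a local version of their phase conditions and gap.

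First, we augment the energy \emph{density} by a divergence. Expanding the result around the rolls produces four multipliers that must vanish, whereas we have only three free functions. Translation invariance supplies the missing equation. The outcome is a pointwise lower bound (Proposition~\ref{prop:bound}), which is the main new ingredient of this paper. Lower bounds obtained by adding a divergence are familiar from the Aviles-Giga functional~\cite{JK}, and the quantity $|\nabla u|^2-F(u)$ that appears in ours resembles the one used by Modica~\cite{Modica}. Second, we impose two phase conditions on every unit disc. They define a local orientation and a local phase, and a gap estimate bounds their distortion by the energy. The minimization then follows the pattern of concentration-compactness~\cite{Lions}.

Section~\ref{sec:augmented} constructs the augmented energy. Section~\ref{sec:phase} introduces the phase conditions and the Burgers number. The ground states and the dislocations are obtained in Section~\ref{sec:results}, and Section~\ref{sec:conclusion} discusses what remains open. Two technical proofs are deferred to Appendices~\ref{app:bound} and~\ref{app:direction}.

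\section{Setting up the augmented energy}\label{sec:augmented}

In this section and in Appendix~\ref{app:bound}, limits and the symbol $o(1)$ refer to $\mu\to0$.

\subsection{Rolls and their variational structure}

We write $\langle\cdot\rangle$ for the mean over a period, and we put $\rho_0=2/\sqrt3$. Rolls exist for an interval of wavenumbers. We select one by condition~\eqref{eq:stress} below, which says that the roll carries no stress.

\begin{lemma}\label{lem:roll}
For small $\mu>0$ there are $k>0$ and a smooth function $V(\xi)=\sum_{j\text{ odd}}V_j\cos j\xi$ such that $U(x)=V(kx)$ solves~\eqref{eq:SH} in one variable, and $\Gamma=(U''+U)/\mu$ satisfies
\begin{equation}\label{eq:stress}
 \langle\Gamma U''\rangle=0 .
\end{equation}
Moreover $k\to1$, and $V\to\rho_0\cos\xi$ and $\Gamma(\xi/k)\to\frac{\rho_0^3}{32}\cos3\xi$ in $C^\infty$.
\end{lemma}
\begin{proof}
Let $k^2=1-\mu\lambda$ and $V=a\cos\xi+\mu w$, where $w$ lies in the closed span of $\cos3\xi,\cos5\xi,\dots$ in $H^4(\R/2\pi\Z)$. Let $\pi_\perp$ be the projection onto these modes, and let $L=1+k^2\partial_\xi^2$. Then $\Gamma=\lambda a\cos\xi+Lw$, and~\eqref{eq:SH} and~\eqref{eq:stress} become
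\[
 \mu\lambda^2a=a-2\langle V^3\cos\xi\rangle,\qquad
 \lambda a^2=2\mu\langle w''Lw\rangle,\qquad
 L^2w=\pi_\perp(V-V^3).
\]
At $\mu=0$ these equations are solved by $a=\rho_0$, $\lambda=0$ and $w=-\frac{\rho_0^3}{256}\cos3\xi$. The derivative with respect to $(a,\lambda,w)$ is triangular there, with invertible diagonal entries, so the implicit function theorem applies. The last equation upgrades the convergence of $w$ to $C^\infty$.
\end{proof}

Let $T=2\pi/k$, $\rho=U(0)$ and $e_*=\langle e(U)\rangle$. Then $\rho\to\rho_0$ and $e_*\to-\frac16$. Translation invariance of the energy gives the conservation law
\[
 \bigl(e(U)-\Gamma U''+\Gamma'U'\bigr)'=U'\bigl(\Gamma''+\Gamma+W'(U)\bigr)=0 .
\]
The conserved quantity has mean $e_*-2\langle\Gamma U''\rangle$, so~\eqref{eq:stress} yields
\begin{equation}\label{eq:noether0}
 e(U)-e_*=\Gamma U''-\Gamma'U' .
\end{equation}

To describe rolls without reference to their position, we use the value of $U$ as a variable. The Chebyshev polynomials satisfy $\cos j\xi=T_j(\cos\xi)$ and $j\sin j\xi=\sin\xi\,T_j'(\cos\xi)$, and each $C^l[-1,1]$ norm of $T_j$ grows polynomially in $j$. Hence a smooth even $2\pi$-periodic function is a smooth function of $\cos\xi$, and an odd one is $\sin\xi$ times such a function. In particular $V=\mathcal V(\cos\xi)$, where $\mathcal V$ tends to $z\mapsto\rho_0z$ and is a diffeomorphism of $[-1,1]$ onto $[-\rho,\rho]$. Therefore every smooth even $T$-periodic function is a smooth function of $U\in[-\rho,\rho]$, and every odd one is $U'$ times such a function. These representations preserve convergence in $C^\infty$, where functions on $[-\rho,\rho]$ are compared after rescaling the interval.

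Whenever a function on $[-\rho,\rho]$ converges in this sense to a polynomial, we extend it smoothly to $\R$. We choose the extension supported in $[-3,3]$, bounded in $C^4$, and convergent to the same polynomial in $C^4[-2,2]$.

We thus have $\Gamma=g(U)$, where $g\to(u^3-u)/8$. Since $U(x+T/2)=-U(x)$, the function $g$ is odd on $[-\rho,\rho]$. For $u\in\R$ define
\[
 f(u)=\mu g(u)-u,\qquad F(u)=2\int_\rho^uf(t)\,dt .
\]
Then $U''=f(U)$ and $(U')^2=F(U)$, and $F\to\frac43-u^2$. The function $F$ is positive on $(-\rho,\rho)$ and has simple zeros at $\pm\rho$. For small $\mu$,
\begin{equation}\label{eq:F}
 |F(u)+u^2|\le2\quad\text{on }\R,\qquad F(u)\le-(|u|-\rho)\quad\text{for }|u|\ge\rho .
\end{equation}
The conservation law~\eqref{eq:noether0} takes the form
\begin{equation}\label{eq:noether}
 \tfrac\mu2g^2+W-e_*=fg-Fg'\qquad\text{on }[-\rho,\rho].
\end{equation}

\subsection{The augmented density}

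For a function $u$ on the plane we put
\[
 s=|\nabla u|^2,\qquad p=s-F(u),\qquad q=\Delta u-f(u).
\]
Both $p$ and $q$ vanish on every translated and rotated copy of $U$. Let $(\nu,t)$ be an orthonormal frame with $\nabla u=|\nabla u|\nu$, and let $\tau=D^2u(t,t)$ and $\sigma=D^2u(\nu,t)$. Then $\det D^2u=(\Delta u-\tau)\tau-\sigma^2$.

The vector field $Y=\Delta u\,\nabla u-D^2u\,\nabla u$ satisfies
\[
 \operatorname{div}Y=2\det D^2u,\qquad Y\cdot\nabla u=s\tau,\qquad Y\cdot\nabla s=2s\det D^2u .
\]
The last identity is the Cayley-Hamilton theorem for the $2\times2$ matrix $D^2u$. Given smooth functions $A(u,s)$ and $K(u,s)$, let
\[
 \Psi=-2\partial_s(sK),\qquad P=A+2sA_s .
\]
Since $\nabla s\cdot\nabla u=2s(\Delta u-\tau)$, the divergence of $A\nabla u+KY$ equals
\begin{equation}\label{eq:N}
 N(u)=-\Psi\det D^2u+(K_u-2A_s)\,s\tau+P\Delta u+sA_u .
\end{equation}
This is a continuous function of $(u,\nabla u,D^2u)$. We define the augmented density by
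\[
 G(u)=e(u)-e_*+N(u).
\]
Substituting $\Delta u=f+q$ gives
\begin{equation}\label{eq:G}
 G=\frac{q^2}{2\mu}+\Psi(\tau^2+\sigma^2-\tau q)+M_0+M_1q+M_2\tau ,
\end{equation}
where the coefficients depend only on $(u,s)$:
\begin{equation}\label{eq:M}
 M_0=\tfrac\mu2g^2+W-e_*+fP+sA_u,\qquad M_1=g+P,\qquad M_2=s(K_u-2A_s)-\Psi f .
\end{equation}

\subsection{Vanishing of the multipliers}

We want $G$ to vanish to second order on rolls. Near the values taken by rolls we choose
\begin{equation}\label{eq:ansatz}
 A=\alpha(u)+\beta(u)\bigl(s-F(u)\bigr),\qquad K=-\tfrac14\gamma(u)s .
\end{equation}
Then $\Psi=\gamma s$. Using $s=F+p$ and $F'=2f$, we find
\begin{equation}\label{eq:Mlocal}
 M_0=R_0+R_3p+\beta'p^2,\qquad M_1=R_1+3\beta p,\qquad M_2=-s\bigl(R_2+\tfrac14\gamma'p\bigr),
\end{equation}
with
\begin{align*}
 R_0&=\tfrac\mu2g^2+W-e_*+f\alpha+F\alpha', & R_1&=g+\alpha+2F\beta,\\
 R_2&=2\beta+f\gamma+\tfrac14F\gamma', & R_3&=\alpha'+f\beta+F\beta' .
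\end{align*}
The functions $R_i(u)$ multiply the terms of order zero and one in $G$. Setting them to zero gives four equations for $\alpha,\beta,\gamma$, and these equations are singular at $u=\pm\rho$. Identity~\eqref{eq:noether} resolves both difficulties.

\begin{theorem}\label{th:multipliers}
For small $\mu$ there are smooth functions $\alpha,\beta,\gamma$ such that $R_0=R_1=R_2=R_3=0$ on $[-\rho,\rho]$. They satisfy
\begin{equation}\label{eq:limits}
 \alpha\to\frac{u^3}{16}-\frac u8,\qquad\beta\to\frac{3u}{32},\qquad\gamma\to\frac3{16}\qquad\text{in }C^\infty .
\end{equation}
\end{theorem}
\begin{proof}
The function $\int_0^x(e_*-e(U))\,dx$ is odd and has period $T/2$. It can therefore be written as $\alpha(U)U'$, with $\alpha$ smooth and odd. Differentiating gives $R_0=0$. By~\eqref{eq:noether}, this equation is equivalent to
\begin{equation}\label{eq:key}
 f(g+\alpha)+F(\alpha'-g')=0 .
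\end{equation}
At $u=\pm\rho$ we have $F=0$ and $f\ne0$, so $g+\alpha$ vanishes there. Hence $\beta=-(g+\alpha)/(2F)$ is smooth, and $R_1=0$.

Since $g+\alpha$ is odd and vanishes at $\pm\rho$, its integral from $-\rho$ to $u$ vanishes to second order at both endpoints. Hence
\[
 \gamma=\frac{4}{F^2}\int_{-\rho}^u(g+\alpha)
\]
is smooth. It satisfies $4FR_2=8F\beta+(\gamma F^2)'=0$, so $R_2=0$.

Differentiating $R_1=0$ gives $2F\beta'=-g'-\alpha'-4f\beta$. Therefore
\[
 2FR_3=F(\alpha'-g')-2Ff\beta=F(\alpha'-g')+f(g+\alpha),
\]
which vanishes by~\eqref{eq:key}.

Integration and division by simple zeros preserve convergence in $C^\infty$. Thus $\alpha,\beta,\gamma$ converge to smooth solutions of $R_0=R_1=R_2=0$ with $\mu=0$, $e_*=-\frac16$, $f=-u$, $F=\frac43-u^2$ and $g=(u^3-u)/8$. Such solutions are unique, because the homogeneous solutions $F^{-1/2}$ for $\alpha$ and $F^{-2}$ for $\gamma$ are unbounded. Substitution shows that they are the polynomials in~\eqref{eq:limits}.
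\end{proof}

Only quadratic terms now remain in $G$, and they are positive for small $\mu$. After a modification of~\eqref{eq:ansatz} for large $u$ and $s$, this gives a bound without any restriction on $u$. Let $\omega(p)=p^2/(1+|p|)$.

\begin{prop}\label{prop:bound}
There is $\mu_0>0$ such that for $0<\mu<\mu_0$ one can choose smooth functions $A,K$ on $\R\times[0,\infty)$ and constants $c,C>0$ with the following properties. For all values of $(u,\nabla u,D^2u)$,
\begin{gather}
 0\le\Psi\le1,\qquad |N|\le C(1+u^2+s+|D^2u|^2),\label{eq:growth}\\
 G\ge q^2+c\,\omega(p).\label{eq:lower}
\end{gather}
Moreover $U^2+(U')^2<\frac32$, and
\begin{equation}\label{eq:upper}
 G\le C\bigl(p^2+q^2+s(\tau^2+\sigma^2)\bigr)\qquad\text{if }u^2+s\le\tfrac32 .
\end{equation}
\end{prop}
\begin{proof}
See Appendix~\ref{app:bound}.
\end{proof}

\begin{remark}
At $\mu=0$ the construction reduces to an identity for periodic solutions of $\Delta u+u=0$ in the plane. With $Q=u^2+|\nabla u|^2$, it reads $\langle u^4\rangle=\frac38\langle Q^2\rangle+\frac3{16}\langle|\nabla Q|^2\rangle$. Since $\langle Q\rangle=2\langle u^2\rangle$, the quartic term is smallest, for given $\langle u^2\rangle$, when $Q$ is constant.
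\end{remark}

From now on $\mu\in(0,\mu_0)$ is fixed, and constants may depend on it. For $u\in H^2_{\loc}(\R^2)$ we define the excess energy and its local version by
\[
 \cJ(u)=\int_{\R^2}G(u)\,dx\in[0,\infty],\qquad j_u(x)=\Bigl(\int_{B_2(x)}G(u)\Bigr)^{1/2}.
\]
By~\eqref{eq:growth}, $N$ is continuous from $H^2_{\loc}$ to $L^1_{\loc}$. It is a divergence for smooth $u$, so by approximation
\begin{equation}\label{eq:null}
 \int\bigl(G(u+\zeta)-G(u)\bigr)\,dx=\int\bigl(e(u+\zeta)-e(u)\bigr)\,dx
\end{equation}
for every compactly supported $\zeta\in H^2$. In the same way, $N(u)$ has mean zero if $u$ is periodic with respect to a lattice. Finally, $|p|\le\omega(p)+\omega(p)^{1/2}$, and $u^2+s\le|p|+2$ by~\eqref{eq:F}. Hence~\eqref{eq:lower} gives, with all norms taken on $B_2(x)$ and $j=j_u(x)$,
\begin{equation}\label{eq:apriori}
 \|q\|_{L^2}\le j,\qquad\|p\|_{L^1}\le C(j+j^2),\qquad\|u\|_{H^1}+\|\Delta u\|_{L^2}\le C(1+j).
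\end{equation}
By interior regularity, the last bound controls $u$ in $H^2$ on smaller discs.

\section{Phase conditions and the Burgers number}\label{sec:phase}

The aim of this section is Proposition~\ref{prop:far}, which describes an arbitrary function of finite excess energy near infinity. There are three steps.
\begin{enumerate}
\item The equations $p=q=0$ characterize rolls, and their only neutral directions are translation and rotation (Lemma~\ref{lem:kernel}).
\item Where the local energy is small, two phase conditions select a nearby roll (Lemma~\ref{lem:small}).
\item The phase conditions remove the neutral directions. This gives a linear estimate for the distance to that roll (Lemma~\ref{lem:gap}), which can be summed over the plane.
\end{enumerate}

Let $n(\theta)=(\cos\theta,\sin\theta)$, and let $\cS$ be the set of rolls
\[
 S_{\theta,\varphi}(y)=U\bigl(n(\theta)\cdot y+\varphi\bigr),\qquad\theta\in\R/2\pi\Z,\quad\varphi\in\R/T\Z .
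\]
Since $U$ is even and has one maximum per period, the only identification among the parameters is $(\theta,\varphi)\sim(\theta+\pi,-\varphi)$. Thus $\cS$ is a Klein bottle, as is well known for smectics~\cite{CAK}. Its tangent space at $S$ is spanned by $\partial_\varphi S$ and $\partial_\theta S$.

\begin{lemma}\label{lem:kernel}
Let $B$ be an open disc.
\begin{enumerate}
\item[(a)] If $u\in H^2_{\loc}(B)$ satisfies $p=q=0$, then $u$ is the restriction of an element of $\cS$.
\item[(b)] If $S\in\cS$ and $w\in H^1_{\loc}(B)$ satisfy $\nabla S\cdot\nabla w=f(S)w$ and $\Delta w=f'(S)w$, then $w\in\operatorname{span}\{\partial_\varphi S,\partial_\theta S\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Since $\Delta u=f(u)$, the function $u$ is smooth. It is not constant, because $F$ and $f$ have no common zero. Near a point where $\nabla u\ne0$ we have $F(u)>0$, so $u=U(\phi)$ with $\phi$ smooth and $U'(\phi)\ne0$. The equations become $|\nabla\phi|=1$ and $\Delta\phi=0$. Hence $2|D^2\phi|^2=\Delta|\nabla\phi|^2=0$, and $u$ agrees with some $S\in\cS$ on an open set. Since $|\Delta(u-S)|\le C|u-S|$, unique continuation gives $u=S$ on $B$.

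(b) The function $w$ is smooth, and we may assume that $S=U(y_1)$. On a small square where $U'\ne0$, the first equation gives $w=U'(y_1)\kappa(y_2)$. Since $U'''=f'(U)U'$, the second gives $\kappa''=0$. On this square $w$ is therefore a combination of $U'$ and $y_2U'$. Both solve the second equation, so unique continuation applies again.
\end{proof}

Rolls are analytic, and $\partial_\varphi S$ and $\partial_\theta S$ are linearly independent on every disc. Restriction to a disc $B$ is therefore a smooth embedding of the compact surface $\cS$ into $L^2(B)$. In particular,
\begin{equation}\label{eq:equiv}
 \|S-S'\|_{H^1(B_4)}\le C\|S-S'\|_{L^2(B)}\qquad\text{for }S,S'\in\cS,
\end{equation}
uniformly over discs $B\subset B_4$ of radius $\frac12$.

On an open neighbourhood $\mathcal T$ of $\cS$ in $L^2(B_1)$ there is a smooth nearest point projection $\Pi:\mathcal T\to\cS$, with bounded first and second derivatives. The roll $S=\Pi v$ satisfies the \emph{phase conditions}
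\begin{equation}\label{eq:phase}
 (v-S,\partial_\varphi S)_{L^2(B_1)}=(v-S,\partial_\theta S)_{L^2(B_1)}=0 .
\end{equation}
For $u\in H^2_{\loc}(\R^2)$ let $u_x=u(x+\cdot)|_{B_1}$ and $O(u)=\{x:u_x\in\mathcal T\}$. On this open set we write
\[
 \Pi u_x=S_{\theta(x),\varphi(x)},\qquad d_u(x)=\|u_x-\Pi u_x\|_{H^1(B_1)} .
\]
The map $x\mapsto u_x\in L^2(B_1)$ is $C^1$, so $(\theta,\varphi)$ can be chosen locally as a $C^1$ function. The orientation $\theta$ is globally defined modulo $\pi$.

\begin{lemma}\label{lem:small}
For every $\eta>0$ there is $\delta>0$, independent of $u$ and $x$, such that $j_u(x)\le\delta$ implies $x\in O(u)$ and $d_u(x)\le\eta$. Moreover,
\begin{equation}\label{eq:modulation}
 |\nabla\theta|+|\nabla\varphi-n(\theta)|\le Cd_u\qquad\text{on }O(u).
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $j_{u_l}(0)\to0$. By~\eqref{eq:apriori}, a subsequence converges in $H^1_{\loc}(B_2)$ to a solution of $p=q=0$. This limit is a roll by Lemma~\ref{lem:kernel}(a), and the first claim follows.

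For the second claim let $S=\Pi u_x$. The function $\partial_iS=n_i(\theta)\partial_\varphi S$ is tangent to $\cS$, so it is fixed by $D\Pi(S)$. Hence
\[
 \partial_i\theta\,\partial_\theta S+\bigl(\partial_i\varphi-n_i(\theta)\bigr)\partial_\varphi S
 =D\Pi(u_x)(\partial_iu)_x-D\Pi(S)\partial_iS .
\]
The right side has $L^2$ norm at most $Cd_u(x)$, and the Gram matrix of $\partial_\theta S$ and $\partial_\varphi S$ is uniformly invertible.
\end{proof}

The next lemma takes the place of a spectral gap.

\begin{lemma}\label{lem:gap}
There are $\eta_0,C>0$ with the following property. If $\overline B_2(x)\subset O(u)$ and $D=\sup_{\overline B_2(x)}d_u\le\eta_0$, then
\[
 d_u(x)\le Cj_u(x)+\tfrac12D .
\]
\end{lemma}
\begin{proof}
Suppose not. After translation there are $u_l$ with $0<D_l\to0$ and $d_{u_l}(0)>l\,j_{u_l}(0)+\frac12D_l$. In particular $j_{u_l}(0)/D_l\to0$. Let $S_l$ be the roll selected at the origin, and let $w_l=(u_l-S_l)/D_l$.

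Two unit discs whose centres are at distance at most $1$ contain a common disc of radius $\frac12$. If the centres lie in $\overline B_2$, then by~\eqref{eq:equiv} the two rolls that approximate $u_l$ on these discs differ by $O(D_l)$ in $H^1(B_4)$. Every point of $\overline B_2$ is reached from the origin in two such steps. Covering $B_2$ by finitely many unit discs, we see that $w_l$ is bounded in $H^1(B_2)$.

Since $f'$ and $f''$ are bounded, the functions $p_l,q_l$ associated with $u_l$ satisfy
\[
 \frac{q_l}{D_l}=\Delta w_l-\frac{f(S_l+D_lw_l)-f(S_l)}{D_l},\qquad
 \frac{p_l}{D_l}=2\nabla S_l\cdot\nabla w_l-2f(S_l)w_l+D_l\,O\bigl(w_l^2+|\nabla w_l|^2\bigr).
\]
By~\eqref{eq:apriori}, the left sides tend to zero in $L^2(B_2)$ and $L^1(B_2)$, respectively. Thus $\Delta w_l$ is bounded in $L^2(B_2)$. Along a subsequence, $S_l\to S$ and $w_l\to w$ in $H^1_{\loc}(B_2)$, and $w$ solves the equations of Lemma~\ref{lem:kernel}(b). Hence $w$ is tangent to $\cS$ at $S$. By~\eqref{eq:phase} it is also orthogonal to the tangent space, so $w=0$. This contradicts $\|w_l\|_{H^1(B_1)}=d_{u_l}(0)/D_l>\frac12$.
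\end{proof}

\begin{prop}\label{prop:far}
Let $\cJ(u)<\infty$. Then $E_R=\{|x|\ge R\}\subset O(u)$ for large $R$, and the following hold.
\begin{enumerate}
\item[(a)] We have $\sum_Q\sup_Qd_u^2<\infty$, where $Q$ runs over the unit lattice squares in $E_R$.
\item[(b)] The orientation and the phase can be chosen as $C^1$ maps $\theta:E_R\to\R$ and $\varphi:E_R\to\R/T\Z$.
\item[(c)] The gradient $\nabla\varphi(x)$ converges to a unit vector as $|x|\to\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $j_u(x)\to0$ as $|x|\to\infty$, Lemma~\ref{lem:small} gives $R$ such that $E_R\subset O(u)$ and $d_u\le\eta_0$ on $E_R$. For $x\in E_R$ we apply Lemma~\ref{lem:gap} repeatedly, $\lfloor(|x|-R)/2\rfloor$ times, and obtain
\[
 d_u(x)\le C\sum_{i\ge0}2^{-i}\Bigl(\int_{B_{2i+2}(x)}G\Bigr)^{1/2}+2^{1-(|x|-R)/2}\eta_0 .
\]
Since $\sum_Q\sup_{x\in Q}\int_{B_{2i+2}(x)}G\le C(i+1)^2\cJ(u)$, the triangle inequality in $\ell^2$ proves (a).

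By (a) and~\eqref{eq:modulation}, $\nabla\theta$ is square integrable near infinity. If $\theta:E_R\to\R/\pi\Z$ had nonzero degree, then $\int_{|x|=r}|\nabla\theta|^2\ge\pi/(2r)$ for all $r\ge R$, which is not integrable in $r$. Hence $\theta$ lifts to $\R$. The lift determines $\varphi$ modulo $T$, and this proves (b). Part (c) is proved in Appendix~\ref{app:direction}.
\end{proof}

Another lift of $\theta$ changes $\varphi$ at most by a sign. For $\cJ(u)<\infty$ we can therefore define the \emph{Burgers number}
\[
 b(u)=\frac1T\Bigl|\oint_{|x|=R}d\varphi\Bigr|\in\{0,1,2,\dots\}.
\]
By homotopy invariance, part (b) and this formula hold for every $R$ with $E_R\subset O(u)$. The number $b(u)$ is unchanged by translations and by compactly supported perturbations of $u$.

\section{Results}\label{sec:results}

Throughout this section $0<\mu<\mu_0$. We begin with the ground states.

\begin{theorem}[\bf Rolls are the ground states]\label{th:ground}
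Let $u\in H^2_{\loc}(\R^2)$ be periodic with respect to any lattice. Then the mean of $e(u)$ over a cell is at least $e_*$, with equality if and only if $u\in\cS$. Every element of $\cS$ is minimal.
\end{theorem}
\begin{proof}
The mean of $e(u)-e_*$ equals that of $G(u)$, which is nonnegative. If it is zero, then $p=q=0$ by~\eqref{eq:lower}, and $u\in\cS$ by Lemma~\ref{lem:kernel}(a). Conversely, $G(S)=0$ for $S\in\cS$ by~\eqref{eq:upper}. Minimality follows from~\eqref{eq:null}.
\end{proof}

Next we check that a dislocation costs a finite amount of energy. As in the formal theory~\cite{SZ,PZM}, the extra period is inserted inside a parabola.

\begin{lemma}\label{lem:test}
There is $u\in C^\infty(\R^2)$ with $\cJ(u)<\infty$ and $b(u)=1$.
\end{lemma}
\begin{proof}
Let $\Xi$ be smooth, with $\Xi=0$ on $(-\infty,-1]$ and $\Xi=1$ on $[1,\infty)$. On $E_2$ define $\phi=x_1+T\,\Xi(x_2/\sqrt{x_1})$ for $x_1>0$, and $\phi=x_1$ for $x_1\le0$. Modulo $T$ we have $\phi=x_1$ outside the region $\mathcal P=\{x_1\ge1,\ x_2^2\le x_1\}$. Hence $\phi:E_2\to\R/T\Z$ is smooth and has degree one. In $\mathcal P$,
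\[
 \partial_1\phi=1+O(x_1^{-1}),\qquad\partial_2\phi=O(x_1^{-1/2}),\qquad D^2\phi=O(x_1^{-1}).
\]
Let $u$ be smooth and equal to $U(\phi)$ on $E_3$. There
\[
 p=F(u)(|\nabla\phi|^2-1),\quad q=f(u)(|\nabla\phi|^2-1)+U'(\phi)\Delta\phi,\quad s(\tau^2+\sigma^2)\le C|D^2\phi|^2 .
\]
For the last bound, note that $t\perp\nabla\phi$ where $s\ne0$, so that $D^2u\,t=U'(\phi)D^2\phi\,t$. For large $|x|$, estimate~\eqref{eq:upper} now shows that $G=O(x_1^{-2})$ in $\mathcal P$ and $G=0$ outside. Since $\int_1^\infty x_1^{-3/2}\,dx_1<\infty$, we have $\cJ(u)<\infty$. Finally, $u_x-S_{0,\phi(x)}\to0$ in $L^2(B_1)$ as $|x|\to\infty$. For a suitable lift, $\varphi-\phi$ therefore tends to zero in $\R/T\Z$, and $b(u)=1$.
\end{proof}

\begin{theorem}[\bf Existence of dislocations]\label{th:dislocation}
Let $m\ge2$ be an integer. Then $\cJ$ attains its infimum on
\[
 \mathcal A_m=\{u\in H^2_{\loc}(\R^2):\ \cJ(u)<\infty,\ m\text{ does not divide }b(u)\}.
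\]
Every minimizer $\tilde u$ is a bounded, smooth and minimal solution of~\eqref{eq:SH}. After a rotation it satisfies~\eqref{eq:main} with $|b|=b(\tilde u)$.
\end{theorem}
\begin{proof}
The class $\mathcal A_m$ is not empty, by Lemma~\ref{lem:test}. Let $u_l$ be a minimizing sequence.

\emph{The defects form finitely many clusters.} By Lemma~\ref{lem:small}, fix $\delta>0$ such that $j_u(x)\le\delta$ implies $x\in O(u)$. Let $Z_l=\{x:j_{u_l}(x)>\delta\}$. This set is not empty, since otherwise $\theta$ and $\varphi$ would lift on the whole plane and $b(u_l)$ would vanish. A subset of $Z_l$ with mutual distances at least $4$ has at most $\cJ(u_l)/\delta^2$ elements. Hence $Z_l$ is covered by a bounded number of discs of radius $4$. We pass to a subsequence and group the discs that stay at bounded distance. This gives a fixed $R$ and points $x_l^1,\dots,x_l^I$ such that
\[
 Z_l\subset\bigcup_{i=1}^IB_R(x_l^i),\qquad|x_l^i-x_l^{i'}|\to\infty\quad\text{for }i\ne i' .
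\]

\emph{Each cluster has a limit.} By~\eqref{eq:apriori} we may assume that $u_l(x_l^i+\cdot)$ converges to some $u^i$, weakly in $H^2_{\loc}$ and strongly in $H^1_{\loc}$. The density $G$ is continuous and nonnegative. It is a polynomial of degree two in $D^2u$, with quadratic part
\[
 \frac1{2\mu}(\Delta u)^2-\Psi\det D^2u\ge\Bigl(\frac1{2\mu}-\frac14\Bigr)(\Delta u)^2\ge0 .
\]
Hence $G$ is convex in $D^2u$, and its integral over any disc is lower semicontinuous under this convergence~\cite[Chapter~3]{Dac}. It follows that
\[
 \cJ(u^i)\le\inf_{\mathcal A_m}\cJ,\qquad j_{u^i}(x)\le\delta\quad\text{for }|x|\ge R .
\]
In particular $E_R\subset O(u^i)$.

\emph{One of the limits is admissible.} On the circle $|x|=R$, the loops $\Pi(u_l)_{x_l^i+x}$ in $\cS$ converge uniformly to $\Pi(u^i)_x$. By Proposition~\ref{prop:far}(b), the orientation of $u^i$ has degree zero on this circle. For large $l$ the same is thus true for $u_l$ on each circle $\partial B_R(x_l^i)$. The orientation of $u_l$ therefore lifts to a real function on $\R^2\setminus\bigcup_iB_R(x_l^i)$. This lift determines a phase with values in $\R/T\Z$ on the same set. By the uniform convergence, its degree on $\partial B_R(x_l^i)$ is $\pm b(u^i)$. Additivity of the degree gives
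\[
 b(u_l)=\sum_{i=1}^I\pm b(u^i).
\]
So $m$ does not divide $b(u^i)$ for at least one $i$, and this $u^i$ is a minimizer.

\emph{Properties of minimizers.} Let $\tilde u$ be any minimizer. Compactly supported perturbations preserve $\mathcal A_m$, so $\tilde u$ is minimal by~\eqref{eq:null}. Hence it is a weak solution of~\eqref{eq:SH}. By~\eqref{eq:apriori} it is bounded in $H^2(B_1(x))$ uniformly in $x$. It is therefore bounded, and by elliptic regularity so are all its derivatives. The map $x\mapsto\tilde u_x$ is then smooth, and so is $\varphi$. Since $d_{\tilde u}(x)\to0$, the derivative bounds imply that $\tilde u_x-\Pi\tilde u_x\to0$ uniformly on $B_1$. Evaluating at the centre gives $\tilde u(x)-U(\varphi(x))\to0$. By Proposition~\ref{prop:far}(c), a rotation brings the limit of $\nabla\varphi$ to $(1,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:intro}]
Apply Theorem~\ref{th:dislocation} with $m=2$. Minimality implies that
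\[
 \int(\Delta\zeta+\zeta)^2+\mu(3\tilde u^2-1)\zeta^2\,dx\ge0
\]
for all $\zeta\in C_c^\infty(\R^2)$. Since $\tilde u$ is bounded, this extends to $H^2(\R^2)$, which is the form domain of the linearization.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Close to onset, we have shown that rolls are the ground states of the planar SH energy and that they support an isolated stationary dislocation. Both statements rest on one pointwise inequality for the augmented density. Translation invariance makes that inequality exact on rolls, and local phase conditions convert it into information on the topology of a pattern.

The result has three limitations. First, we do not identify the Burgers number. Letting $m$ vary in Theorem~\ref{th:dislocation} shows that the Burgers numbers of minimal dislocations have greatest common divisor one. To obtain $b(u)=1$ by our method, one must exclude that a minimizing sequence splits into larger dislocations of opposite signs. Second, minimality gives spectral stability, and we make no claim about nonlinear stability under the gradient flow. Third, we have not computed $\mu_0$.

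The last point seems suited to a computer-assisted proof. Sections~\ref{sec:phase} and~\ref{sec:results} use only the shape of the roll and the properties of $G$. The bound~\eqref{eq:lower} is an inequality in five real variables, whose coefficients are determined by one periodic orbit. It could therefore be tested with interval arithmetic at given values of $\mu$. Another natural question concerns disclinations, around which the orientation has nonzero degree. By Proposition~\ref{prop:far}(b) they have infinite excess energy, so their construction would need a further renormalization.

\appendix

\section{Proof of the pointwise bounds}\label{app:bound}

We prove Proposition~\ref{prop:bound}. We first treat the limit $\mu=0$ globally in $(u,s)$, and then insert the exact coefficients near the rolls.

\emph{The limiting coefficients.} Choose a smooth, concave and nondecreasing $\Lambda$ with $\Lambda(s)=s$ on $[0,3]$ and $\Lambda=4$ on $[5,\infty)$. Then $0\le s\Lambda'\le\Lambda\le\min(s,4)$. Choose a smooth odd $h$ with $h(u)=u^3$ for $|u|\le4$ and $48\le h'(u)\le\min(3u^2,49)$ for $|u|\ge4$. Then $uh(u)\le u^4$. Put
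\[
 A^0=-\frac u4+\frac5{32}h(u)+\frac3{32}u\Lambda(s),\qquad
 \Psi^0=\frac3{16}s\Lambda'(s),\qquad K^0=-\frac1{2s}\int_0^s\Psi^0 ,
\]
and $P^0=A^0+2sA^0_s$. We have $0\le\Psi^0\le\frac34$ and $2sA^0_s=u\Psi^0$. For $|u|\le4$ and $s\le3$, the functions $A^0,K^0$ are given by~\eqref{eq:ansatz} with the limits~\eqref{eq:limits} and $F=\frac43-u^2$.

Let $H=W+\frac16-uP^0+sA^0_u$. From $uh\le u^4$ and $\Lambda+2s\Lambda'\le3\Lambda$ we get
\[
 H\ge\frac16-\frac{u^2}4+\frac{3u^4}{32}-\frac{9u^2\Lambda}{32}+s\Bigl(\frac{5h'}{32}+\frac{3\Lambda}{32}-\frac14\Bigr).
\]
For $|u|\le4$ we use $h'=3u^2$ and $s\ge\Lambda$, and that $\Lambda\ge3$ whenever $s>\Lambda$. For $|u|\ge4$ we use $\Lambda\le4$ and $h'\ge48$. This gives
\[
 H\ge\frac3{32}\Bigl(u^2+\Lambda-\frac43\Bigr)^2+\frac{s-\Lambda}{32}\quad(|u|\le4),\qquad
 H\ge\frac{u^4}{128}+7s\quad(|u|\ge4).
\]
Consequently, with an absolute constant $c_1>0$,
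\begin{equation}\label{eq:H}
 H\ge c_1(1+u^4+s)\qquad\text{if }u^2+s\ge\tfrac32 .
\end{equation}

\emph{The exact coefficients.} Let $\chi$ be a smooth function of $u^2+s$ that equals $1$ for $u^2+s\le\frac32$ and $0$ for $u^2+s\ge2$. With the extensions of the functions from Theorem~\ref{th:multipliers}, define
\[
 A=A^0+\chi\bigl(\alpha+\beta(s-F)-A^0\bigr),\qquad K=K^0-\tfrac14\chi\bigl(\gamma-\tfrac3{16}\bigr)s .
\]
Then~\eqref{eq:ansatz} holds for $u^2+s\le\frac32$. The functions $A-A^0$ and $(K-K^0)/s$ are supported in $\{u^2+s\le2\}$ and tend to zero in $C^2$. On that set we therefore have $\Psi=(\frac3{16}+o(1))s$ and $M_2=o(1)s$. Outside it, $\Psi=\Psi^0$ and $M_2=-\mu g\Psi^0$. For small $\mu$ it follows that $0\le\Psi\le1$, and that
\[
 M_2=\Psi m_2\qquad\text{with }\sup|m_2|=o(1).
\]
Moreover $A_u$ and $sK_u$ are bounded, and $|P|+|sA_s|\le C(1+|u|)$, uniformly in $\mu$. This proves~\eqref{eq:growth}.

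Completing squares gives
\[
 \Psi(\tau^2-\tau q+m_2\tau)\ge-\tfrac14(q-m_2)^2\ge-\tfrac12(q^2+m_2^2),\qquad M_1q\ge-\frac{q^2}{4\mu}-\mu M_1^2 .
\]
For $\mu\le\frac16$ we obtain from~\eqref{eq:G}
\begin{equation}\label{eq:reduced}
 G\ge q^2+M_0-\mu M_1^2-\tfrac12m_2^2 .
\end{equation}

\emph{The region $u^2+s\ge\frac32$.} Since $g$ has fixed compact support, \eqref{eq:M} shows that $M_0=H+o(1)$ uniformly, and that $|M_1|\le C(1+|u|)$. By~\eqref{eq:H} and~\eqref{eq:reduced}, $G\ge q^2+\frac12c_1(1+u^4+s)$ for small $\mu$. Since $\omega(p)\le|p|\le u^2+s+2$, this implies~\eqref{eq:lower}.

\emph{The region $u^2+s\le\frac32$.} Here~\eqref{eq:Mlocal} applies. Each $R_i$ vanishes on $[-\rho,\rho]$ and converges in $C^2[-2,2]$ to a polynomial, which must then be zero. For $|u|\ge\rho$ we have $p\ge-F(u)\ge|u|-\rho$ by~\eqref{eq:F}. Taylor's theorem at $\pm\rho$ thus gives $|R_0|\le o(1)p^2$ and $|R_i|\le o(1)|p|$ for $i=1,2,3$, throughout the region. Since $\beta'\to\frac3{32}$, $\gamma\to\frac3{16}$ and $\gamma'\to0$, we conclude that
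\[
 M_0=\bigl(\tfrac3{32}+o(1)\bigr)p^2,\qquad|M_1|\le C|p|,\qquad
 m_2=-\frac{R_2+\frac14\gamma'p}{\gamma}=o(1)|p| .
\]
Now~\eqref{eq:reduced} gives $G\ge q^2+\frac1{16}p^2$ for small $\mu$, which completes the proof of~\eqref{eq:lower}. The same three estimates, inserted in~\eqref{eq:G} with $\Psi=\gamma s$, give~\eqref{eq:upper}. Finally, $U^2+(U')^2\to\frac43<\frac32$ uniformly. \qed

\section{The direction at infinity}\label{app:direction}

We prove Proposition~\ref{prop:far}(c). The bound $\nabla\theta\in L^2$ alone would allow the orientation to drift slowly. We exclude this by showing that the phase behaves like a distance function on large scales.

\emph{A single-valued phase.} Subtracting a multiple of the polar angle from $\varphi$ and lifting, we obtain a real function $\Phi$ on $E_R$ with $|\nabla\Phi-\nabla\varphi|\le C/|x|$. After modifying $\Phi$ and $\theta$ on a bounded set, we may assume that both are $C^1$ on $\R^2$. Let $r=|\nabla\Phi-n(\theta)|$. By~\eqref{eq:modulation} and Proposition~\ref{prop:far}(a), $r$ and $\nabla\theta$ tend to zero at infinity, and $\sum_Q\sup_Qr^3<\infty$. For each fixed $\ell$ we therefore have
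\begin{equation}\label{eq:affine}
 \sup_{|y|\le\ell}\bigl|\Phi(x+y)-\Phi(x)-n(\theta(x))\cdot y\bigr|\to0\qquad\text{as }|x|\to\infty .
\end{equation}
In particular $\Phi$ is unbounded above and below. A unit square meets a line in a segment of length at most $\sqrt2$. It meets the circles $\partial B_\varrho(x)$ only for $\varrho$ in an interval of length at most $\sqrt2$. H\"older's inequality thus gives, for all $x,y,z$ and $\ell$,
\begin{equation}\label{eq:lip}
 |\Phi(y)-\Phi(z)|\le|y-z|+C|y-z|^{2/3},\qquad\int_0^\ell\max_{\partial B_\varrho(x)}r\;d\varrho\le C\ell^{2/3}.
\end{equation}

\emph{Growth on discs.} The function $M(\varrho)=\max_{\overline B_\varrho(x)}\Phi$ is Lipschitz and nondecreasing. If the maximum is attained at a boundary point $y$, then $M'(\varrho)\ge|\nabla\Phi(y)|\ge1-r(y)$, provided the derivative exists. Otherwise it is attained in the critical set $\mathcal C$ of $\Phi$, which is compact. If $\mathcal C\neq\emptyset$, fix $y_1$ with $\Phi(y_1)>\max_{\mathcal C}\Phi$. The second case then requires $\operatorname{dist}(x,\mathcal C)\le\varrho\le|x-y_1|$, and the length of this interval is bounded independently of $x$. Integrating, and arguing in the same way for $-\Phi$, we obtain for all $x$ and all $\ell\ge1$
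\begin{equation}\label{eq:maxmin}
 \max_{\overline B_\ell(x)}\Phi\ge\Phi(x)+\ell-C\ell^{2/3},\qquad
 \min_{\overline B_\ell(x)}\Phi\le\Phi(x)-\ell+C\ell^{2/3}.
\end{equation}

\emph{Convergence.} Let this maximum and minimum be attained at $x+\ell v^+_\ell(x)$ and $x-\ell v^-_\ell(x)$, where $|v_\ell^\pm|\le1$. For $\ell'\in\{\ell,2\ell\}$, estimates~\eqref{eq:lip} and~\eqref{eq:maxmin} give
\[
 |\ell v_\ell^++\ell'v_{\ell'}^-|\ge\ell+\ell'-C\ell^{2/3}.
\]
The square of the left side is at most $(\ell+\ell')^2-\ell\ell'|v_\ell^+-v_{\ell'}^-|^2$. Hence $|v_\ell^+-v_{\ell'}^-|\le C\ell^{-1/6}$. Along $\ell=2^i$, both $v_\ell^+(x)$ and $v_\ell^-(x)$ therefore converge to a common limit $v(x)$, and $|v_\ell^\pm(x)-v(x)|\le C\ell^{-1/6}$ uniformly in $x$.

Comparing in the same way the maximum around $x$ with the minimum around another point $x'$, and letting $\ell\to\infty$, we find $|v(x)+v(x')|\ge2$. Thus $v(x)=v$ is a constant unit vector. By~\eqref{eq:affine}, $v_\ell^+(x)-n(\theta(x))\to0$ as $|x|\to\infty$ for fixed $\ell$. It follows that
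\[
 \limsup_{|x|\to\infty}|n(\theta(x))-v|\le C\ell^{-1/6}\qquad\text{for every }\ell=2^i .
\]
So $n(\theta)\to v$, and $\nabla\varphi\to v$ by~\eqref{eq:modulation}. \qed

\begin{thebibliography}{99}
\bibitem{BB} J.~B. van den Berg and D.~Blanco. Stability of patterns in variational systems with continuous symmetries: a computer-assisted approach. arXiv preprint, November 2026.
\bibitem{BM} E.~A. Brener and V.~I. Marchenko. Nonlinear theory of dislocations in smectic crystals: an exact solution. \emph{Phys. Rev. E}, 59:R4752, 1999.
\bibitem{CAK} B.~G. Chen, G.~P. Alexander, and R.~D. Kamien. Symmetry breaking in smectics and surface models of their singularities. \emph{Proc. Natl. Acad. Sci. USA}, 106:15577--15582, 2009.
\bibitem{CH} M.~C. Cross and P.~C. Hohenberg. Pattern formation outside of equilibrium. \emph{Rev. Mod. Phys.}, 65:851--1112, 1993.
\bibitem{Dac} B.~Dacorogna. \emph{Direct Methods in the Calculus of Variations}. Springer, second edition, 2008.
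\bibitem{DR} S.~Daneri and E.~Runa. Exact periodic stripes for minimizers of a local/nonlocal interaction functional in general dimension. \emph{Arch. Ration. Mech. Anal.}, 231:519--589, 2019.
\bibitem{EV} N.~M. Ercolani and S.~C. Venkataramani. A variational theory for point defects in patterns. \emph{J. Nonlinear Sci.}, 19:267--300, 2009.
\bibitem{GS} A.~Giuliani and R.~Seiringer. Periodic striped ground states in Ising models with competing interactions. \emph{Comm. Math. Phys.}, 347:983--1007, 2016.
\bibitem{HS1} M.~Haragus and A.~Scheel. Dislocations in an anisotropic Swift-Hohenberg equation. \emph{Comm. Math. Phys.}, 315:311--335, 2012.
\bibitem{HS2} M.~Haragus and A.~Scheel. Grain boundaries in the Swift-Hohenberg equation. \emph{European J. Appl. Math.}, 23:737--759, 2012.
\bibitem{JK} W.~Jin and R.~V. Kohn. Singular perturbation and the energy of folds. \emph{J. Nonlinear Sci.}, 10:355--390, 2000.
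\bibitem{LM} A.~Leizarowitz and V.~J. Mizel. One dimensional infinite-horizon variational problems arising in continuum mechanics. \emph{Arch. Ration. Mech. Anal.}, 106:161--194, 1989.
\bibitem{Lions} P.-L. Lions. The concentration-compactness principle in the calculus of variations. The locally compact case, part 1. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 1:109--145, 1984.
\bibitem{LS} D.~J.~B. Lloyd and A.~Scheel. Continuation and bifurcation of grain boundaries in the Swift-Hohenberg equation. \emph{SIAM J. Appl. Dyn. Syst.}, 16:252--293, 2017.
\bibitem{MN} D.~Meiron and A.~C. Newell. The shape of stationary dislocations. \emph{Phys. Lett. A}, 113:289--292, 1985.
\bibitem{Mielke} A.~Mielke. Instability and stability of rolls in the Swift-Hohenberg equation. \emph{Comm. Math. Phys.}, 189:829--853, 1997.
\bibitem{MPT} V.~J. Mizel, L.~A. Peletier, and W.~C. Troy. Periodic phases in second-order materials. \emph{Arch. Ration. Mech. Anal.}, 145:343--382, 1998.
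\bibitem{Modica} L.~Modica. A gradient bound and a Liouville theorem for nonlinear Poisson equations. \emph{Comm. Pure Appl. Math.}, 38:679--684, 1985.
\bibitem{PZM} Y.~Pomeau, S.~Zaleski, and P.~Manneville. Dislocation motion in cellular structures. \emph{Phys. Rev. A}, 27:2710--2726, 1983.
\bibitem{SW} A.~Scheel and Q.~Wu. Small-amplitude grain boundaries of arbitrary angle in the Swift-Hohenberg equation. \emph{Z. Angew. Math. Mech.}, 94:203--232, 2014.
\bibitem{SZ} E.~D. Siggia and A.~Zippelius. Dynamics of defects in Rayleigh-B\'enard convection. \emph{Phys. Rev. A}, 24:1036--1049, 1981.
\bibitem{SH} J.~Swift and P.~C. Hohenberg. Hydrodynamic fluctuations at the convective instability. \emph{Phys. Rev. A}, 15:319--328, 1977.
\end{thebibliography}

\end{document}
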